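\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\renewcommand\P{\mathbb{P}}
\newcommand\HH{\mathbb{H}\mathrm{H}}
\newcommand\CH{\mathbb{C}\mathrm{H}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\SU{\mathrm{SU}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Jac{\mathrm{Jac}}
\newcommand\sgn{\mathrm{sgn}}
\newcommand\cO{\mathcal{O}}
\newcommand\eps{\varepsilon}
\newcommand\bs{\backslash}

\begin{document}

\title[Compact totally complex submanifolds]{Compact totally complex submanifolds\\ of quaternionic hyperbolic manifolds}
\author{Claude}
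\date{Autonomous unpublished manuscript}

\begin{abstract}
For $2\le n\le 9$ we construct a lattice $\Gamma\subset\Sp(n,1)$ and a closed horizontal subvariety of maximal dimension in the twistor space of $\Gamma\bs\HH^n$ which is not totally geodesic. This solves a problem of Carlson and Toledo. The lattice is cocompact for $n\le4$. For $n=2$ we obtain a compact immersed maximal totally complex submanifold of a closed quaternionic hyperbolic manifold, whose fundamental group has Zariski dense image in $\Sp(2,1)$.
\end{abstract}
\maketitle

\section{Introduction}

A quaternionic hyperbolic manifold is a quotient $M=\Gamma\bs\HH^n$ ($n\ge2$) of the quaternionic hyperbolic space by a torsion-free discrete subgroup of $\Sp(n,1)$. Its twistor space $\Gamma\bs D$ is a complex manifold of dimension $2n+1$ which fibres over $M$ in two-spheres, and the horizontal distribution is a holomorphic contact structure (details are recalled in the next section). A horizontal complex submanifold of $\Gamma\bs D$ has dimension at most $n$ and projects to a \emph{totally complex} submanifold of $M$. In dimension $n$ the projection is called \emph{maximal} totally complex, or MTC. The standard examples are the quotients of totally geodesic complex hyperbolic subspaces $\CH^n\subset\HH^n$.

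These submanifolds arise in the study of harmonic maps of rank greater than two from compact K\"ahler manifolds to locally symmetric spaces of negative curvature. There is no such map to a real hyperbolic manifold (Sampson \cite{Sa}). A map to a complex hyperbolic manifold is holomorphic or antiholomorphic (Siu \cite{Si}), and a map to a quotient of the Cayley plane factors through a totally geodesic complex ball (Carlson and Hern\'andez \cite{CH}). In the quaternionic case Carlson and Toledo \cite[\S6]{CT1} proved that the map lifts to a horizontal holomorphic map into the twistor space. This leaves open whether it has to factor through a totally geodesic ball as well.

In \cite{CT2} the same authors found a non-geodesic horizontal subvariety of maximal dimension for the group $\mathrm{SO}(4,28)$, using periods of weighted hypersurfaces (see also \cite{Kh}). They end that paper with the problem which had motivated it: \emph{find discrete groups $\Gamma\subset\Sp(n,1)$ and closed horizontal subvarieties of $\Gamma\bs D$ that are not totally geodesic.} The difficulty is global, since horizontal submanifolds are locally as plentiful as holomorphic functions. Horizontal curves are also easier to come by; see \cite{Br} for surface groups acting on $\HH^1$. As far as we know, there was no example of dimension at least two with $\Gamma$ a lattice. Our first theorem gives examples of the largest possible dimension.

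\begin{theorem}\label{main}
For $2\le n\le9$ there are a torsion-free lattice $\Gamma\subset\Sp(n,1)$ and an irreducible closed horizontal subvariety $X\subset\Gamma\bs D$ of dimension $n$ such that:
\begin{enumerate}
\item $X$ is not totally geodesic, and the fundamental group of its normalization has Zariski dense image in $\Sp(n,1)$;
\item if $n\le4$, then $M=\Gamma\bs\HH^n$ is compact, and there is a harmonic map of rank $2n$ from an $n$-dimensional projective manifold to $M$ whose image on fundamental groups is Zariski dense.
\end{enumerate}
\end{theorem}

Thus the theorem of Carlson and Hern\'andez has no quaternionic analogue, even for maps of maximal rank. In Section \ref{surfaces} we obtain $X$ from the periods of elliptic surfaces with an action of a binary polyhedral group $G\subset\SU(2)$, by keeping the part of the cohomology which transforms like $\C^2$. Passing to an isotypic component is the device used by Deligne and Mostow \cite{DM} for cyclic covers of the line, and the use of Jacobian rings follows \cite{CT2}.

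The subvariety $X$ may be singular. Our second theorem says that for $n=2$ its normalization is smooth and immersed.

\begin{theorem}\label{smooth}
There are a closed quaternionic hyperbolic manifold $M$ of real dimension $8$, a smooth complex projective surface $N$ and an MTC immersion $N\to M$ which is not totally geodesic. The image of $\pi_1(N)$ is Zariski dense in $\Sp(2,1)$.
\end{theorem}

We do not know whether Theorem \ref{main} holds for $n\ge10$, although non-geodesic compact horizontal \emph{surfaces} exist for every $n\ge2$ (Remark \ref{alln}). Nor do we know whether our monodromy groups have finite index in $\Gamma$.

\smallskip
\noindent{\bf Notation.} We write $R_m$ for the space of binary forms of degree $m$ in $s,t$. Groups act on forms and on cohomology by pull-back, and $R_m^\chi$ is the subspace on which $G$ acts by the character $\chi$. The binary tetrahedral and octahedral groups are $2T\subset2O$, and $\sgn$ is the non-trivial character of $2O$. The group $2D_m$, of order $4m$, is generated by $\mathrm{diag}(e^{\pi i/m},e^{-\pi i/m})$ and $(s,t)\mapsto(t,-s)$. Finally $\bar G=G/\{\pm1\}$.

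\section{Preliminaries}\label{prelim}

Let $V$ be a complex vector space of dimension $2n+2$ with a symplectic form $\Omega$ and an antilinear map $j$, $j^2=-1$, such that $h(w,w')=\Omega(w,jw')$ is Hermitian of signature $(2,2n)$. The group preserving $\Omega$ and $h$ is $\Sp(n,1)$. The space $\HH^n$ consists of the $h$-positive quaternionic lines, the twistor space $D\subset\P(V)$ consists of the $h$-positive complex lines, and $\pi:D\to\HH^n$ takes a line to its quaternionic span. The horizontal distribution is given by $\Omega(w,dw)=0$.

The fibre of $\pi$ is the unit sphere in the rank three bundle $Q\subset\mathrm{End}\,T\HH^n$ which defines the quaternionic-K\"ahler structure. On the horizontal space at $I\in Q$, the map $d\pi$ is an isomorphism carrying the complex structure to $I$.

\begin{definition}
An immersed submanifold $N$ of $\Gamma\bs\HH^n$ is \emph{totally complex} if locally along $N$ there is a unit section $I$ of $Q$ with $I(TN)=TN$ and $I'(TN)\perp TN$ for all $I'\in Q$ orthogonal to $I$. It is \emph{MTC} if moreover $\dim_\R N=2n$.
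\end{definition}

The composition of $\pi$ with a horizontal holomorphic map from a K\"ahler manifold is harmonic. If the map is an immersion, the composition is a totally complex immersion (see \cite[\S6]{CT1}, \cite{AM}).

Let $U\subset V$ be a Lagrangian subspace on which $h$ has signature $(1,n)$. Then $\P(U)\cap D$ is a horizontal ball, and it projects onto a totally geodesic $\CH^n$. Every totally geodesic $\CH^n$ is obtained in this way, and its only horizontal complex lifts are the balls in $\P(U)$ and $\P(jU)$ (see \cite[\S2]{GT}). The totally geodesic $n$-dimensional horizontal subvarieties of $\Gamma\bs D$ are the images of these balls.

We now explain how $D$ occurs as a period domain. Let $G\subset\SU(2)$ be a finite non-abelian group, so that $R_1$ is irreducible of quaternionic type. Consider a smooth projective family of simply connected surfaces over a smooth connected quasi-projective variety $Y$, with a fibrewise action of $G$. Let $\Lambda$ be the second integral cohomology of a fibre, with intersection form $\langle\,,\rangle$. We make two assumptions.
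\begin{itemize}
\item[(H1)] $R_1$ has multiplicity $1$ in $H^{2,0}$ and multiplicity $2n$ in $H^{1,1}$, with $n\geq2$.
\item[(H2)] No Galois conjugate of $R_1$, other than $R_1$, occurs in $H^{2,0}$.
\end{itemize}
Put $V=\Hom_G(R_1,\Lambda_\C)$, and for $w,w'\in V$ define
\begin{equation}\label{omega}
\Omega(w,w')=\langle w(s),w'(t)\rangle-\langle w(t),w'(s)\rangle,
\end{equation}
together with $(jw)(s)=-\overline{w(t)}$ and $(jw)(t)=\overline{w(s)}$. Each fibre gives a decomposition $V=V^{2,0}\oplus V^{1,1}\oplus V^{0,2}$ with summands of dimensions $1,2n,1$. By the Hodge--Riemann relations $h$ is positive on the two lines and negative on $V^{1,1}$.

We thus have a monodromy representation $\rho:\pi_1(Y)\to\Sp(n,1)$ and an equivariant holomorphic period map $\Phi:\widetilde Y\to D$, $y\mapsto V^{2,0}_y$, on the universal cover. The $\Omega$-orthogonal of $V^{2,0}$ is $V^{2,0}\oplus V^{1,1}$, so $\Phi$ is horizontal by Griffiths transversality.

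\begin{lemma}\label{lattice}
The image of $\rho$ lies in a lattice $\Gamma_0\subset\Sp(n,1)$, which is cocompact if the character of $R_1$ is not rational.
\end{lemma}

\begin{proof}
Let $\Lambda_1\subset\Lambda_\Q$ be the subspace whose complexification is the sum of the isotypic components of the Galois conjugates $R'$ of $R_1$. Let $\mathbf G$ be the $\Q$-group of isometries of $\Lambda_1$ commuting with $G$. Then $\mathbf G(\R)$ is the product of the quaternionic unitary groups of the spaces $\Hom_G(R',\Lambda_\C)$. By (H2) the factors with $R'\ne R_1$ are compact.

The stabilizer of $\Lambda\cap\Lambda_1$ is a lattice in $\mathbf G(\R)$ by \cite{BH}, and it contains the monodromy. We let $\Gamma_0$ be its projection to $\Sp(n,1)$. If there is a compact factor, a unipotent element of $\mathbf G(\Q)$ is trivial in that factor, hence in all factors by Galois conjugation. The lattice is then cocompact, again by \cite{BH}.
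\end{proof}

We shall use two standard results on integral variations of Hodge structure. They apply to the variation on $\Lambda_1$, in whose period domain $D$ is a closed submanifold.

\begin{theorem}\label{hodge}
\emph{(a) (Griffiths \cite[\S9]{Gr})} Suppose that the image of $\rho$ lies in a torsion-free subgroup $\Gamma\subset\Gamma_0$. Then the period map $Y\to\Gamma\bs D$ extends to a proper holomorphic map on a Zariski open subset $Y'\supset Y$ of a smooth projective compactification of $Y$.

\emph{(b) (Deligne, Andr\'e; see \cite[Theorem 1]{An}, \cite[III.A]{GGK})} Let $H$ be the identity component of the Zariski closure of the image of $\rho$. Then $H$ is semisimple, it is normalized by the Weil operator at every point of $\widetilde Y$, and $\Phi(\widetilde Y)$ lies in a single $H$-orbit.
\end{theorem}

\begin{lemma}\label{dense}
Suppose that $\Phi$ has generic rank $n$ and that $\Phi(\widetilde Y)$ is not contained in $\P(U)$ for any Lagrangian subspace $U$. Then the image of $\rho$ is Zariski dense in $\Sp(n,1)$.
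\end{lemma}

\begin{proof}
The Weil operator at $y$ induces the geodesic symmetry at $\pi\Phi(y)$. By Theorem \ref{hodge}(b), the image of $\pi\Phi$ therefore lies in a totally geodesic $H$-orbit $\Sigma$. This orbit contains a piece of an MTC submanifold, whose tangent spaces have real dimension $2n$ and span $T\HH^n$ over the quaternions.

A totally geodesic submanifold of $\HH^n$ is a real, complex or quaternionic hyperbolic subspace, or lies in a quaternionic line \cite{CG}. Hence $\Sigma$ is a $\CH^n$ or the whole of $\HH^n$. In the first case an open subset of $\widetilde Y$ is mapped into one of the two lifts of $\Sigma$. By analytic continuation so is all of $\widetilde Y$, against the hypothesis.

So $\Sigma=\HH^n$. The Lie algebra of $H$ is stable under a Cartan involution and contains its $(-1)$-eigenspace, which generates $\mathfrak{sp}(n,1)$.
\end{proof}

\section{Symmetric elliptic surfaces}\label{surfaces}

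Let $k\ge3$ and let $(A,B)\in R_{4k}\oplus R_{6k}$ with $\Delta=4A^3+27B^2\ne0$. We denote by $\bar S(A,B)$ the Weierstrass fibration over $\P^1$ with equation
\[
F=x^3+A(s,t)\,x+B(s,t)-y^2=0,
\]
and by $\sigma$ its zero section. We recall some facts from \cite{Mi}. If there is no point at which $A$ vanishes to order $\ge4$ and $B$ to order $\ge6$, then $\bar S$ has only rational double points. Its minimal resolution $q:S\to\P^1$ is then simply connected, with $K_S=q^*\cO(k-2)$, and its singular fibres lie over the zeros of $\Delta$. The holomorphic two-forms are
\[
\omega_\varphi=\varphi\,(s\,dt-t\,ds)\wedge dx/y,\qquad\varphi\in R_{k-2}.
\]
Writing $J=A^3/B^2$, so that $\Delta=B^2(4J+27)$, we have the following criterion.
\begin{itemize}
\item[$(*)$] Assume that $B$ vanishes simply at each common zero of $A$ and $B$. Then $\bar S$ has one singular point over each critical point of $J$ with value $-27/4$, and no others. Over a simple critical point the singularity is a node.
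\end{itemize}

Let $\eps$ be a character of $G$ with $\eps^6=1$. If $A\in R_{4k}^{\eps^4}$ and $B$ is invariant, then $G$ acts on $\bar S$ by
\[
(s,t,x,y)\mapsto\big(g(s,t),\,\eps(g)^2x,\,\eps(g)^3y\big),
\]
and $g^*\omega_\varphi=\eps(g)^{-1}\omega_{\varphi\circ g}$. We shall use Klein's forms \cite{Kle}
\begin{gather*}
f_4=s^4+2\sqrt{-3}\,s^2t^2+t^4,\qquad f_6=st(s^4-t^4),\qquad f_8=s^8+14s^4t^4+t^8,\\
f_{12}=s^{12}-33s^8t^4-33s^4t^8+t^{12},\qquad f_{12}^2=f_8^3-108f_6^4 .
\end{gather*}
The group $2O$ fixes $f_8$ and multiplies $f_6$ and $f_{12}$ by $\sgn$. The group $2T$ multiplies $f_4$ by a character of order three.

Our families are listed in Table \ref{families}. In each row $z=v/u$ is the quotient map $\P^1\to\P^1/\bar G$, and the parameter space is
\[
P=\big\{(A,B)=(A_0\,\alpha(u,v),\,B_0\,\beta(u,v))\big\},
\]
where $\alpha$ and $\beta$ run over the forms of degrees $a$ and $b$. Thus $\dim P=a+b+2=n+1$.

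For $n\ge3$ we let $\eps$ be the character of the form $c$ and put $(\varphi_1,\varphi_2)=(cs,ct)$. For $n=2$ we take $\eps=\sgn$ and $(\varphi_1,\varphi_2)=(\partial_tf_6,-\partial_sf_6)$. In all rows $c$ is the greatest common divisor of $\varphi_1$ and $\varphi_2$, the form $A$ has character $\eps^4$, the form $B$ is invariant, and the map
\[
\iota:R_1\to H^{2,0},\qquad s\mapsto[\omega_{\varphi_1}],\quad t\mapsto[\omega_{\varphi_2}],
\]
is $G$-equivariant.

\begin{table}[ht]
\small\centering
\begin{tabular}{|c|c|c|c|l|l|c|l|c|}
\hline
$n$&$G$&$k$&$c$&$u,\ v$&$A_0$&$a$&$B_0$&$b$\\ \hline
2&$2O$&7&$1$&$108f_6^4,\ f_8^3$&$f_6^2f_8^2$&0&$f_6f_{12}$&1\\
3&$2D_4$&3&$1$&$s^4t^4,\ s^8+t^8$&$s^2t^2$&1&$st(s^8-t^8)$&1\\
4&$2O$&11&$f_8$&$108f_6^4,\ f_8^3$&$f_6^2f_8$&1&$f_6f_{12}$&2\\
5&$2D_3$&3&$1$&$s^3t^3,\ s^6-t^6$&$1$&2&$s^6+t^6$&2\\
6&$2T$&7&$f_4$&$f_6^2,\ f_{12}$&$f_4$&2&$f_6$&3\\
7&$2D_2$&3&$1$&$s^2t^2,\ s^4+t^4$&$1$&3&$f_6$&3\\
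8&$2D_3$&5&$st$&$s^3t^3,\ s^6-t^6$&$st$&3&$s^6+t^6$&4\\
9&$2T$&11&$f_8$&$f_6^2,\ f_{12}$&$f_8$&3&$f_6$&5\\ \hline
\end{tabular}\medskip
\caption{The families}\label{families}
\end{table}

Let $P^\circ\subset P$ be the Zariski open set where $\bar S$ is smooth. It is not empty. Indeed $B_0$ has simple zeros, so $(*)$ applies to a general pair, and after rescaling $A$ the number $-27/4$ is not a critical value of $J$.

For $(A,B)\in P^\circ$, contracting $\sigma$ gives the quasi-smooth hypersurface $F=0$ in $\P(1,1,2k,3k)$. Let
\[
\Jac=\C[s,t,x]/(3x^2+A,\ F_s,\ F_t)
\]
be its Jacobian ring. The residue calculus (\cite{St}; see also \cite[\S2]{CT2}) identifies $H^{2,0}$ with $\Jac_{k-2}$. It identifies the part of $H^{1,1}$ orthogonal to $\sigma$ and to the fibre with $\Jac_{7k-2}$. Both identifications are equivariant after twisting by $\eps^{-1}$. Up to a non-zero constant, the derivative of the Hodge structure in the direction $(\dot A,\dot B)$ is multiplication by $\dot Ax+\dot B$.

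\begin{proposition}\label{numbers}
The family over $P^\circ$ satisfies \emph{(H1)} and \emph{(H2)}. The character of $R_1$ is irrational exactly when $n\le4$.
\end{proposition}

\begin{proof}
The space $\Jac_{7k-2}$ is the quotient of $R_{7k-2}\oplus xR_{5k-2}$ by $R_{k-1}F_s\oplus R_{k-1}F_t$. The last sum is direct because the three generators of the ideal form a regular sequence. Since $R_1\otimes R_m=R_{m+1}\oplus R_{m-1}$, we have the equality of virtual $G$-modules
\[
\Jac_{7k-2}=R_{7k-2}+\eps^2R_{5k-2}-R_k-R_{k-2}.
\]
Put $d_m=\dim R_m^\eps$ and $d'_m=\dim R_m^{\eps^{-1}}$. The same Clebsch--Gordan rule shows that the multiplicities of $R_1$ in $H^{2,0}$ and $H^{1,1}$ are
\begin{align*}
m^{2,0}&=d_{k-1}+d_{k-3},\\
m^{1,1}&=d_{7k-1}+d_{7k-3}+d'_{5k-1}+d'_{5k-3}-d_{k+1}-2d_{k-1}-d_{k-3}.
\end{align*}

To find these dimensions, recall the forms which cut out the three exceptional orbits of $\bar G$:
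\begin{itemize}
\item $f_6,f_8,f_{12}$ for $2O$, with stabilizers of orders $4,3,2$;
\item $f_4,f_8/f_4,f_6$ for $2T$, with stabilizers of orders $3,3,2$;
\item $st$ and $s^m\pm i^mt^m$ for $2D_m$, with stabilizers of orders $m,2,2$.
\end{itemize}
A semi-invariant has an invariant divisor. It is therefore a monomial in these three forms, with exponents smaller than the respective orders, times a form in $u,v$. For example $R_{46}^{\sgn}=f_6f_8^2\,(\C u+\C v)$ for $2O$. Counting in this way gives Table \ref{dims}, from which $m^{2,0}=1$ and $m^{1,1}=2n$.

\begin{table}[ht]
\small\centering
\begin{tabular}{|c|cccc|ccc|}
\hline
$n$&$d_{7k-1}$&$d_{7k-3}$&$d'_{5k-1}$&$d'_{5k-3}$&$d_{k+1}$&$d_{k-1}$&$d_{k-3}$\\ \hline
2&2&2&1&1&0&1&0\\
3&3&2&1&2&1&0&1\\
4&3&3&2&2&1&0&1\\
5&4&3&2&3&1&0&1\\
6&4&4&3&3&1&0&1\\
7&6&4&3&4&2&0&1\\
8&6&5&4&4&2&0&1\\
9&6&6&5&4&2&0&1\\ \hline
\end{tabular}\medskip
\caption{Dimensions of spaces of semi-invariants}\label{dims}
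\end{table}

For $2D_2$, $2D_3$ and $2T$ the character of $R_1$ is rational, and (H2) is empty. For $2D_4$ and $2O$ it generates $\Q(\sqrt2)$. When $n=3$ we have $H^{2,0}\cong R_1$, so (H2) holds. For $2O$ the conjugate of $R_1$ is $R_1\otimes\sgn$. It does not occur in $H^{2,0}$, because there are no invariants of degree $4$ or $6$ (case $n=2$) and no forms with character $\sgn$ of degree $8$ or $10$ (case $n=4$).
\end{proof}

\begin{proposition}\label{rank}
The period map of the family over $P^\circ$ has generic rank $n$.
\end{proposition}

\begin{proof}
Take a general $(A,B)$ and put $W=A_sB_t-A_tB_s$. Since $J$ is not constant, $W\neq0$. Hence a polynomial vector field $\xi$ on $\C^2$ is determined by the pair $(\xi A,\xi B)$. Table \ref{families} shows that the zeros of $c$ are simple, and that at each of them $A$ vanishes simply while $B$ does not vanish. By Euler's formula $W$ does not vanish there.

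Let $(\dot A,\dot B)\in P$ lie in the kernel of $d\Phi$. Then $\varphi_i(\dot Ax+\dot B)=0$ in $\Jac_{7k-2}$ for $i=1,2$. This means that there are polynomial vector fields $\xi_1,\xi_2$ with
\[
\varphi_i\,(\dot A,\dot B)=(\xi_iA,\xi_iB).
\]
It follows that $\varphi_2\xi_1=\varphi_1\xi_2$. As $\varphi_1/c$ and $\varphi_2/c$ are coprime, we can write $\xi_i=(\varphi_i/c)\,\xi$, and then $c\,(\dot A,\dot B)=(\xi A,\xi B)$. Since $W\ne0$ at the zeros of $c$, the field $\xi$ vanishes there. So $\xi=c\,\xi_0$ with $\xi_0$ linear, and $(\dot A,\dot B)=(\xi_0A,\xi_0B)$.

The pairs $(A,B)$ and $(\dot A,\dot B)$ transform by the same characters, so by uniqueness $\xi_0$ commutes with $G$. By Schur's lemma it is a multiple of the Euler field. Thus the kernel has dimension at most one and the rank is at least $n$. A horizontal map cannot have larger rank.
\end{proof}

\section{Closed horizontal subvarieties: proof of Theorem \ref{main}}

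It remains to check the second hypothesis of Lemma \ref{dense}. We do this by following a node whose position on $\P^1$ varies.

\begin{lemma}\label{nodes}
In each family there is a holomorphic disc $\tau\mapsto(A_\tau,B_\tau)\in P$ and a non-constant holomorphic map $\tau\mapsto r(\tau)\in\P^1$ with the following properties. The $\bar G$-orbit of $r(\tau)$ is free, $B_\tau$ does not vanish on it, and the singular set of $\bar S(A_\tau,B_\tau)$ consists of one node over each point of this orbit.
\end{lemma}

\begin{proof}
We treat $n\geq3$ and $n=2$ separately.

\emph{Case 1: $n\ge3$.} Here $a,b\ge1$, so we may take
\[
A=\lambda A_1\,(v-z_1u),\qquad B=B_1\,(v-z_2u),
\]
where $A_1/A_0$ and $B_1/B_0$ are general forms in $u,v$ of degrees $a-1$ and $b-1$. Then
\[
J=\lambda^3J_1(z)\,\frac{(z-z_1)^3}{(z-z_2)^2},
\]
with $J_1$ a fixed rational function. Fix a general $z_2$ and let $z_1\ne z_2$ tend to $z_2$. The hypothesis of $(*)$ is satisfied.

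In a small disc around $z_2$ the logarithmic derivative
\[
\frac{J_1'}{J_1}+\frac3{z-z_1}-\frac2{z-z_2}
\]
has exactly one zero. This zero is simple and equals $z_0=3z_2-2z_1+O((z_1-z_2)^2)$. The value of $J/\lambda^3$ at $z_0$ is non-zero and tends to $0$.

Outside the preimage of that disc in $\P^1$, the function $J/\lambda^3$ is the product of the fixed function $J_1(z)(z-z_2)$ and a factor converging uniformly to $1$. Its non-zero critical values there stay bounded away from $0$.

So, for $z_1$ close to $z_2$, we may choose $\lambda$ with $J(z_0)=-27/4$, and the only critical points of $J$ with this value are those lying over $z_0$. They are simple and form a free orbit. Since $z_0$ varies with $z_1$, the claim follows from $(*)$.

\emph{Case 2: $n=2$.} Write
\begin{equation}\label{octa}
A=9\alpha\,f_6^2f_8^2,\qquad B=f_6f_{12}\,(\beta v+\gamma u),\qquad(\alpha,\beta,\gamma)\in\C^3 .
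\end{equation}
Using $f_8^3=108f_6^4z$ and $f_{12}^2=108f_6^4(z-1)$ we find
\begin{equation}\label{disc}
\Delta=27\cdot108^3f_6^{14}\,C(z),\qquad C(z)=\alpha^3z^2+(z-1)(\beta z+\gamma)^2 .
\end{equation}
For $\beta=1$, $\gamma=\tau^2/(\tau-2)$ and $\alpha^3=-4(\tau-1)^3/(\tau-2)^2$ one has
\[
C(z)=(z-\tau)^2\Big(z-\frac{\tau^2}{(\tau-2)^2}\Big).
\]
For general $\tau$ the two roots are distinct and differ from the branch values $0,1,\infty$ of $z$. The common zeros of $A$ and $B$ are those of $f_6$, where $B$ vanishes simply. Again the claim follows from $(*)$.
\end{proof}

\begin{lemma}\label{nonlinear}
The image of the period map $\Phi:\widetilde{P^\circ}\to D$ is not contained in $\P(U)$ for any Lagrangian subspace $U\subset V$.
\end{lemma}

\begin{proof}
For $p\in\widetilde{P^\circ}$ let $\iota_p\in V$ be the generator of $V^{2,0}_p$ defined in Section \ref{surfaces}. Suppose that $\Omega(\iota_p,\iota_{p'})=0$ for all $p,p'$.

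Take the disc of Lemma \ref{nodes}, shrunk so that $c(r(\tau))\ne0$, and consider the surfaces $\bar S(A_\tau,(1+\eta)B_\tau)$ for small $\eta$. As $B_\tau(r(\tau))\neq0$, near each node this family has the form $x_1^2+x_2^2+x_3^2=\eta$ in suitable coordinates. In particular it is smooth for $\eta\ne0$. Let $\delta$ be the vanishing cycle of the node over $r(\tau)$. The other vanishing cycles are its translates $g\delta$, $g\in\bar G$, each defined up to sign. By the Picard--Lefschetz formula, the monodromy around $\eta=0$ is
\[
T(e)=e+\sum_{g\in\bar G}\langle e,g\delta\rangle\,g\delta .
\]

Let $p,p'$ lie in one connected component of the preimage in $\widetilde{P^\circ}$ of the set $\{\eta\ne0\}$ of parameters $(\tau,\eta)$. The vector $T\iota_{p'}$ is again a value of $\iota$, so $\Omega(\iota_p,T\iota_{p'}-\iota_{p'})=0$. By \eqref{omega} this reads
\[
\sum_{g\in\bar G}\det\begin{pmatrix}\langle\iota_p(s),g\delta\rangle&\langle\iota_p(t),g\delta\rangle\\ \langle\iota_{p'}(s),g\delta\rangle&\langle\iota_{p'}(t),g\delta\rangle\end{pmatrix}=0 .
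\]
The maps $\iota_p,\iota_{p'}$ are equivariant and $G\subset\mathrm{SL}_2$, so all the determinants are equal. Hence they vanish, and the vectors $(\int_\delta\omega_{\varphi_1},\int_\delta\omega_{\varphi_2})$ at any two such points are proportional.

On the other hand the local form of the family gives, in an affine chart of $\P^1$,
\[
\int_\delta\omega_\varphi=\sqrt\eta\,\big(\mu(\tau)\,\varphi(r(\tau))+o(1)\big)\qquad(\eta\to0),
\]
where $\mu(\tau)\ne0$ does not depend on $\varphi$. Therefore $\varphi_1/\varphi_2$ is constant along $r(\tau)$. This is impossible, since neither $\varphi_1/\varphi_2$ nor $r$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{numbers} and Lemma \ref{lattice}, the monodromy of the family over $P^\circ$ lies in a lattice $\Gamma_0$, which is cocompact for $n\le4$. Choose a torsion-free subgroup $\Gamma\subset\Gamma_0$ of finite index, and let $Y\to P^\circ$ be the connected finite cover corresponding to $\rho^{-1}(\Gamma)$.

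By Theorem \ref{hodge}(a) and Remmert's proper mapping theorem, the closure $X$ of the image of $Y$ in $\Gamma\bs D$ is an irreducible analytic subvariety. It is horizontal, and it has dimension $n$ by Proposition \ref{rank}. By Lemma \ref{nonlinear} and analytic continuation, no open subset of $X$ lies in the image of a totally geodesic ball. By Lemma \ref{dense} the image of $\pi_1(Y)$ is Zariski dense. The map $Y\to X$ lifts to the normalization of $X$, and (1) follows.

If $n\le4$ then $\Gamma\bs D$ is compact. So the variety $Y'$ of Theorem \ref{hodge}(a) is compact, hence projective, of dimension $n+1\ge3$. A general hyperplane section has the same fundamental group, and the period map still has generic rank $n$ on it. Its composition with the twistor projection is the harmonic map required in (2).
\end{proof}

\begin{remark}\label{alln}
Let $m>2$. In the family with $n=2$, add to $\Lambda_1$ the sum of $m-2$ copies of the irreducible rational $G$-module containing $R_1$, with a negative definite invariant form. The proof of Lemma \ref{lattice} then gives a cocompact lattice in $\Sp(m,1)$ containing $\Gamma_0$. Passing to finite index, we obtain a compact non-geodesic horizontal surface in the twistor space of a closed quaternionic hyperbolic manifold of real dimension $4m$.
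\end{remark}

\section{The octahedral family: proof of Theorem \ref{smooth}}

From now on $n=2$, $G=2O$ and $k=7$, and $P=\C^3$ is the family \eqref{octa}. The pencil spanned by $\varphi_1,\varphi_2$ has no base points, because $f_6$ has simple zeros. The special feature of this family is that its members degenerate only very mildly.

\begin{lemma}\label{mild}
For every $(A,B)\in P\setminus\{0\}$ the surface $\bar S(A,B)$ has only rational double points, and its minimal resolution has at least $14$ singular fibres.
\end{lemma}

\begin{proof}
The polynomial $C$ in \eqref{disc} is not constant. Indeed it is cubic if $\beta\ne0$, and it equals $\alpha^3z^2+\gamma^2(z-1)$ otherwise. So $\Delta\ne0$, and $\Delta$ vanishes on a $\bar G$-orbit disjoint from the zeros of $f_6$. Such an orbit has at least $8$ points. Moreover $A$ and $B$ both vanish at the six zeros of $f_6$.

If $\alpha\ne0$, the zeros of $A$ have order $2$. If $\alpha=0$, then $B\neq0$. Its zeros have order at most $5$ on $f_6=0$, and order at most $3$ elsewhere. In either case the singularities are rational double points.
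\end{proof}

Next we need an infinitesimal Torelli theorem which uses only a pencil of two-forms. The Koszul argument is that of \cite{LWP}; see \cite{Klo} for its application to elliptic surfaces and the full canonical system. For $\theta\in H^1(S,T_S)$ and $\omega\in H^0(K_S)$ we write $\theta\cdot\omega\in H^{1,1}(S)$ for the contraction.

\begin{lemma}\label{torelli}
Let $q:S\to\P^1$ be the minimal resolution of a Weierstrass fibration with rational double points and with more than $2k-2$ singular fibres. Let $\Pi\subset H^0(K_S)$ be a pencil without base points. If $\theta\in H^1(T_S)$ satisfies
\[
\theta\cdot\omega=0\quad(\omega\in\Pi),\qquad\langle\theta\cdot\omega,\sigma\rangle=0\quad(\omega\in H^0(K_S)),
\]
then $\theta=0$.
\end{lemma}

\begin{proof}
Write $K=K_S$ and let $\nu$ be the normal bundle of $\sigma$. We have $T_S\otimes K=\Omega^1_S$ and $\nu\otimes K=K_\sigma$. The Koszul complex of $\Pi$ gives the exact sequences
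\begin{gather*}
0\to T_S\to\Omega^1_S\otimes\Pi^*\to\Omega^1_S\otimes K\to0,\\
0\to\nu\to K_\sigma\otimes\Pi^*\to K_\sigma\otimes K\to0,
\end{gather*}
and restriction to $\sigma$ maps the first to the second. By the first hypothesis $\theta=\partial\psi$ for some $\psi\in H^0(\Omega^1_S\otimes K)$.

The map $H^0(K)\to H^0(K|_\sigma)$ is bijective. So, by Serre duality on $\sigma$, the second hypothesis says that $\theta$ maps to zero in $H^1(\nu)$. The connecting map of the second sequence is injective because $H^0(K_\sigma)=0$. Hence the pull-back of $\psi$ to $\sigma$ vanishes.

Now $\psi\wedge dq$ is a section of $K^2\otimes q^*T_{\P^1}=q^*\cO(2k-2)$, that is, a binary form of degree $2k-2$. It vanishes at the critical points of $q$, and every singular fibre contains such a point. Therefore $\psi\wedge dq=0$.

Along a smooth fibre, $\psi$ is then a section of the conormal bundle tensored with $K$, and this line bundle is trivial. The section vanishes where the fibre meets $\sigma$, so it vanishes identically. Thus $\psi=0$ and $\theta=0$.
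\end{proof}

\begin{proposition}\label{local}
Every $p_0\in P\setminus\{0\}$ has a neighbourhood $P_0$ with the following property. There is a compact subset $E$ of a locally closed complex submanifold of $D$ of dimension two such that all the values of the period map over $P_0\cap P^\circ$ lie in $\Gamma_0\cdot E$.
\end{proposition}

\begin{proof}
By Lemma \ref{mild} the Weierstrass family has only rational double points near $p_0$. We apply the theorem of Brieskorn and Tyurina \cite[Theorem 4.28]{KM} at each singular point. It gives a finite surjective map $(\mathcal T,0)\to(P,p_0)$ from a reduced irreducible germ, and a smooth proper family $(S_\tau)_{\tau\in \mathcal T}$ which is fibrewise the minimal resolution of the pulled back family. Put $S=S_0$ and identify each $H^2(S_\tau,\Z)$ with $H^2(S,\Z)$.

The preimage $\mathcal T^\circ$ of $P^\circ$ is connected and dense. For $\tau\in \mathcal T^\circ$ the group $G$ acts on $S_\tau$, and the resulting action on $H^2(S,\Z)$ does not depend on $\tau$. We use this action, although it need not be induced by automorphisms of $S$. Parallel transport in $P^\circ$ identifies $H^2(S,\Z)$ with the $G$-lattice $\Lambda$.

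The forms $\omega_\varphi$ extend holomorphically over the resolved family. By continuity $H^{2,0}(S_\tau)$ is $G$-stable for all $\tau\in \mathcal T$, and $\Hom_G(R_1,H^{2,0}(S_\tau))$ is the line spanned by $\iota_\tau$. In particular $S$ defines a decomposition $V=V^{2,0}\oplus V^{1,1}\oplus V^{0,2}$ in which $V^{1,1}$ is symplectic of dimension $4$.

Let $\mathcal K$ be the base of the Kuranishi family of $S$, whose Zariski tangent space is $H^1(T_S)$. Let $\kappa:\mathcal T\to\mathcal K$ be a classifying map, and let $Z\subset\mathcal K$ be the smallest analytic subgerm containing $\kappa(\mathcal T)$. The spaces $H^{2,0}$ form a holomorphic subbundle of the trivial bundle with fibre $\Lambda_\C$ over $\mathcal K$, compatibly with base change \cite[\S5]{De}. By Griffiths' formula, its derivative along a Zariski tangent vector $\theta$ is $\omega\mapsto\theta\cdot\omega$.

The conditions that $H^{2,0}$ be $G$-stable and orthogonal to $\sigma$ are analytic, and they hold on $\kappa(\mathcal T)$. Hence they hold on $Z$. We obtain a holomorphic map $\Phi_Z:Z\to D$ such that $\Phi_Z\circ\kappa$ is a branch of the period map on $\mathcal T^\circ$. For $\theta$ in the Zariski tangent space $T_0Z$ we have
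\[
d\Phi_Z(\theta)=\theta\cdot\iota_0\in V^{1,1},\qquad\langle\theta\cdot\omega,\sigma\rangle=0\quad\text{for all }\omega\in H^0(K_S).
\]
Since $14>2k-2$, Lemma \ref{torelli} shows that $d\Phi_Z$ is injective on $T_0Z$.

Its image is isotropic. To see this, represent $\theta,\theta'$ by Dolbeault forms and write locally $\omega_{\varphi_i}=g_i\,\omega_0$ with $\omega_0$ nowhere zero. The form
\[
(\theta\cdot\omega_{\varphi_1})\wedge(\theta'\cdot\omega_{\varphi_2})=g_1g_2\,(\theta\cdot\omega_0)\wedge(\theta'\cdot\omega_0)
\]
is unchanged when $\varphi_1$ and $\varphi_2$ are exchanged. By \eqref{omega}, $\Omega(\theta\cdot\iota_0,\theta'\cdot\iota_0)=0$. Consequently $\dim T_0Z\le2$.

On the other hand $\dim Z\ge2$, because $\Phi_Z\circ\kappa$ has generic rank two by Proposition \ref{rank}. So $Z$ is a smooth germ of dimension two and $\Phi_Z$ is an embedding. We take for $E$ a compact neighbourhood of $\Phi_Z(0)$ in $\Phi_Z(Z)$. For $P_0$ we take a neighbourhood of $p_0$ contained in the image of $(\Phi_Z\circ\kappa)^{-1}(E)$.
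\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Let $\Gamma$ and $X$ be as in the proof of Theorem \ref{main} for $n=2$, so that $M=\Gamma\bs\HH^2$ and $X$ are compact. Replacing $(A,B)$ by $(\lambda^4A,\lambda^6B)$ with $\lambda>0$ does not change the periods. All values of the period map are therefore attained over the unit sphere of $P$.

Cover this sphere by finitely many of the neighbourhoods given by Proposition \ref{local}, with compact sets $E_1,\dots,E_l$. The group $\Gamma_0$ acts properly on $D$, so the sets $\gamma E_i$ ($\gamma\in\Gamma_0$) form a locally finite family. Their union is closed, and hence contains the preimage of $X$.

It follows that the germ of $X$ at any point lies in a finite union of smooth two-dimensional germs. As $X$ has pure dimension two, each of its local branches is one of these germs. So the normalization $N$ of $X$ is a compact connected complex manifold, and $N\to\Gamma\bs D$ is a horizontal holomorphic immersion.

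The tautological line bundle of $D$, with the metric $h$, has positive curvature in horizontal directions \cite[\S2]{GT}. Hence $N$ is projective by Kodaira's theorem. The composition $N\to M$ is an MTC immersion, and the image of $\pi_1(N)$ is Zariski dense by Theorem \ref{main}(1). This image preserves no proper totally geodesic submanifold of $\HH^2$, so the immersion is not totally geodesic.
\end{proof}

\end{document}
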